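\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cstar}{\ensuremath{\mathrm C^\ast}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Oinf}{\mathcal O_\infty}
\newcommand{\Otwo}{\mathcal O_2}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title[The original bootstrap class]{The original bootstrap class contains every nuclear $\cstar$-algebra satisfying the UCT}
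\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bootstrap class of Rosenberg and Schochet, defined without closure under KK-equivalence, is shown to contain all separable nuclear \cstar-algebras satisfying the UCT. In fact, each of them arises from a commutative \cstar-algebra by a bounded number of stable isomorphisms, inductive limits and crossed products by $\R$. If crossed products by the circle are allowed as well, then every separable nuclear \cstar-algebra arises. The main tool is a geometric resolution whose middle term is the crossed product of a Kirchberg algebra by a flow.
\end{abstract}

\maketitle

\section{Introduction: the problem and its solution}

Two classes of separable nuclear \cstar-algebras go by the name of bootstrap class. The first, which we denote by $\cN_0$, is the one for which Rosenberg and Schochet proved the universal coefficient theorem (UCT) in \cite{RS}. It is the smallest class that contains the separable type I algebras and is closed under stable isomorphism, inductive limits, extensions, and crossed products by $\Z$ and by $\R$. The two-out-of-three property for extensions is often added to this list. The second class, $\cN$, is required in addition to be closed under KK-equivalence \cite[22.3.4]{BlK}. It consists precisely of the separable nuclear \cstar-algebras satisfying the UCT, or equivalently, of those which are KK-equivalent to commutative ones \cite[22.3 and 23.10.5]{BlK}. The two are also known as the small and the large bootstrap class; see \cite[IV.3.1 and V.1.5]{BlOA}.

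We have $\cN_0\subseteq\cN$, and the problem is whether equality holds. In other words, can every nuclear \cstar-algebra satisfying the UCT actually be \emph{constructed} from type I algebras? To our knowledge this has remained open, even in the following case.

\begin{example}\label{ex:cone}
For any separable nuclear \cstar-algebra $A$, the cone $CA=C_0(0,1]\otimes A$ is contractible and so belongs to $\cN$. Its obvious decompositions into ideals and quotients all involve $A$, which is not known to satisfy the UCT. A construction of $CA$ by the operations defining $\cN_0$ has to avoid these pieces altogether, as long as the UCT problem is unsolved.
\end{example}

The closest earlier results concern algebras with a tensorial absorption property. Kirchberg algebras satisfying the UCT lie in $\cN_0$, by the Kirchberg--Phillips theorem and R\o rdam's crossed product models \cite[Sections 4.3 and 8.4]{Rordam}. So do the unital, simple, stably finite, $\mathcal Z$-stable members of $\cN$, which by classification are limits of subhomogeneous algebras (see \cite[Theorem 6.2]{TWW} and \cite{CETWW}). Without simplicity, Kirchberg and R\o rdam \cite{KR} proved that $A\otimes\Otwo\otimes\K$ is a crossed product by $\Z$ of a limit of type I algebras, for every separable nuclear $A$. They ask whether the factor $\Otwo$ can be omitted \cite[Question 1.3]{KR}, which would solve the UCT problem. We prove an iterated version of such a decomposition, assuming only the UCT, which is necessary for it.

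Our starting point is that a crossed product by a flow can be undone by another one, although it may change the structure of an algebra completely. The following classical example will be used throughout.

\begin{example}\label{ex:D}
Let $G=\mathrm{PSL}_2(\R)$, let $\Gamma\subseteq G$ be a torsion-free cocompact lattice, and let $P\cong\R\rtimes\R$ be the subgroup of upper triangular matrices. Set
\[
 M\coloneqq\Gamma\backslash G,\qquad D\coloneqq C(G/P)\rtimes\Gamma .
\]
Then $M$ is a compact smooth manifold and $G/P$ is the boundary circle of $\Gamma$. The action of $\Gamma$ on it is amenable, and $D$ is a unital Kirchberg algebra \cite{AD,LS}. By Green's symmetric imprimitivity theorem \cite[Chapter 4]{Williams}, $D$ is stably isomorphic to
\[
 C(M)\rtimes P\cong\big(C(M)\rtimes\R\big)\rtimes\R .
\]
By Takai duality, two further crossed products by $\R$ lead from $D$ back to $C(M)$, up to stable isomorphism.
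\end{example}

\begin{defn}\label{def:prec}
For separable \cstar-algebras $A$ and $B$, we write $A\prec B$ if $A$ can be reached from $B$ in finitely many steps, each of which replaces an algebra $E$ by
\begin{enumerate}
\item[(a)] an algebra stably isomorphic to $E$;
\item[(b)] a crossed product $E\rtimes\R$; or
\item[(c)] the inductive limit of a sequence $E\to E\to E\to\cdots$.
\end{enumerate}
\end{defn}

We now state our results; the proofs occupy the remaining sections.

\begin{thm}\label{thm:main}
For a separable \cstar-algebra $A$, the following are equivalent.
\begin{enumerate}
\item $A$ is nuclear and satisfies the UCT.
\item $A\prec C(Z)$ for some compact metrizable space $Z$.
\item $A$ belongs to the smallest class which contains the separable commutative \cstar-algebras and is closed under stable isomorphism, inductive limits and crossed products by $\R$.
\item $A$ belongs to $\cN_0$.
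\end{enumerate}
In particular, $\cN_0=\cN$. In \textup{(2)}, five inductive limits and nine crossed products suffice.
\end{thm}

Thus the equality holds whether or not the two-out-of-three property is included in the definition of $\cN_0$. The next theorem shows that closure under KK-equivalence is redundant for larger classes too. It involves no UCT assumption.

\begin{thm}\label{thm:KK}
Let $\cC$ be a class of separable nuclear \cstar-algebras which contains $\C$ and is closed under stable isomorphism, inductive limits, extensions and crossed products by $\R$. Then $\cC$ contains every separable nuclear \cstar-algebra which is KK-equivalent to one of its members, and $\cC$ has the two-out-of-three property for extensions.
\end{thm}

As usual, the connecting maps of an inductive limit need not be injective. In the presence of the two-out-of-three property, one may insist that they are.

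\begin{cor}\label{cor:injective}
The class $\cN$ is the smallest class of separable nuclear \cstar-algebras which contains $\C$, has the two-out-of-three property, and is closed under stable isomorphism, crossed products by $\R$, and inductive limits with injective connecting maps.
\end{cor}

Finally, one further operation produces all separable nuclear \cstar-algebras.

\begin{cor}\label{cor:all}
Let $\cC$ be a class which contains the separable commutative \cstar-algebras and is closed under stable isomorphism, inductive limits and crossed products by $\R$. Suppose that $\cC$ is also closed under one of the following:
\begin{enumerate}
\item passing to quotients;
\item passing to ideals;
\item crossed products by $\T$.
\end{enumerate}
Then $\cC$ contains every separable nuclear \cstar-algebra.
\end{cor}

The weaker form of (3) in which crossed products by $\Z$ and by all compact metrizable abelian groups are allowed can also be deduced from \cite{KR} by duality.

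One step of the proofs shares its shape with the $\partial$-free geometric resolutions of Enders, Schemaitat and Tikuisis \cite{EST}, who present a given algebra as a quotient of one that is manufactured from a Kirchberg algebra. In Section \ref{sec:res} we construct resolutions of this shape in which the manufacturing is done by a flow. They exist for a special class of unital algebras, and Section \ref{sec:unital} reduces the general case to this one. Section \ref{sec:Kirchberg} treats the Kirchberg algebras themselves.

\subsection*{Conventions and first reductions}
Inductive limits are taken over sequences, and a flow is a continuous action of $\R$. We write $S=C_0(\R)$ and $SA=S\otimes A$, and $\tilde A$ is $A$ with a new unit adjoined. All tensor products are spatial. A $^*$-homomorphism $A\to B$ is \emph{full} if the image of each nonzero element generates $B$ as an ideal. Kirchberg algebras are separable, nuclear, simple and purely infinite, but need not satisfy the UCT. We use freely that they absorb $\Oinf$ \cite{KP}, and that KK-equivalent Kirchberg algebras are stably isomorphic \cite{Phillips}, \cite[Theorem C]{Gabe}. We also use that $A\rtimes\R$ is KK-equivalent to $SA$ for every flow on $A$ \cite{FS}.

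We call $A$ a \emph{retract} of $E$ if there are $^*$-homomorphisms $s\colon A\to E$ and $\pi\colon E\to A$ with $\pi\circ s=\id_A$. A \emph{KK-retract} is defined in the same way, with KK-elements in place of $s$ and $\pi$.

\begin{lemma}\label{lem:basic}
Let $A$, $E$ and $Y$ be separable nuclear \cstar-algebras.
\begin{enumerate}
\item If $A$ is a retract of $E$, then $A\prec E$.
\item For every flow on $A$ we have $A\prec A\rtimes\R\prec A$. In particular, $A\prec SA\prec A$.
\item If $A\prec E$, then $A\otimes Y\prec E\otimes Y$.
\item $A\prec A\otimes C(M)\prec A\otimes D\prec A\otimes C(M)$, and $D$ is KK-equivalent to $C(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the limit of the sequence $E\to E\to\cdots$ with connecting maps $s\circ\pi$ is $A$. Part (2) is Takai duality, $(A\rtimes\R)\rtimes\R\cong A\otimes\K$, and $SA$ is the crossed product by the trivial flow. For (3), each step in Definition \ref{def:prec} commutes with tensoring by $Y$. For (4), $A$ is a retract of $A\otimes C(M)$, since $M$ is compact. The rest follows from Example \ref{ex:D}, parts (2) and (3), and Bott periodicity.
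\end{proof}

We call a class of separable nuclear \cstar-algebras \emph{saturated} if it contains $\C$, has the two-out-of-three property, and is closed under inductive limits and under KK-equivalence among separable nuclear algebras. The smallest saturated class is $\cN$. We write $\langle A\rangle$ for the smallest saturated class containing $A$.

A saturated class $\cL$ is closed under stable isomorphism, suspension and crossed products by $\R$. It is closed under crossed products by $\Z$, since these are stably isomorphic to crossed products of mapping tori by $\R$. It is also closed under tensoring with members of $\cN$, because for $A\in\cL$ the class $\{Y: A\otimes Y\in\cL\}$ is saturated.

\section{Geometric resolutions by flows}\label{sec:res}

The geometric resolutions of \cite{RS} are mapping cone sequences, in which the algebra to be resolved appears, suspended, as the ideal. In \cite{EST} it appears as the quotient, and the boundary maps in K-theory vanish. That construction begins with a $^*$-homomorphism defined on a Kirchberg algebra, and makes it surjective by taking a free product with a cone.

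Both constructions control the KK-class of the middle term. This is of no use for our problem, since the cones involved are just those of Example \ref{ex:cone}. Our resolutions have the same shape as those in \cite{EST}, but we do not require freeness of the K-groups, and ask instead that the middle term be the crossed product of a Kirchberg algebra by a flow. Our resolutions will even split.

The middle term is a noncommutative relative of Floyd's nonhomogeneous minimal set \cite{Floyd}. It lives over a solenoid and has the given algebra as one of its fibres. The flow is produced by fast approximation with periodic flows, in the spirit of \cite{AK} and of Elliott's intertwining argument. Full endomorphisms play the role of the point evaluations in Goodearl's simple limits \cite{Goodearl}.

\begin{thm}\label{thm:resolution}
Let $R$ be a nonzero unital separable \cstar-algebra such that $\id_R$ is homotopic to a full endomorphism. Then there is a split extension
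\[
 0\longrightarrow I\longrightarrow E\stackrel{\pi}{\longrightarrow}R\longrightarrow0
\]
and a flow $\alpha$ on $E$, such that $E$ is an inductive limit of copies of $C(\T,R)$ and $E\rtimes_\alpha\R$ is simple.
\end{thm}

\begin{proof}
Let $\psi$ be a full endomorphism homotopic to $\id_R$. Running through the homotopy forwards and backwards, we get a point-norm continuous, $1$-periodic family $(\phi_y)_{y\in\R}$ of endomorphisms of $R$ with
\[
 \phi_0=\id_R,\qquad \phi_y=\psi\quad\text{for } y\in[\tfrac14,\tfrac34].
\]
All $\phi_y$ are unital, by continuity.

\emph{Step 1: the extension.}
We shall choose integers $1=L_1<L_2<\cdots$, each dividing the next. Let $E_n\cong C(\T,R)$ be the algebra of continuous $L_n$-periodic functions $\R\to R$, with the translation flow $(\sigma_tf)(x)=f(x+t)$. Define unital $^*$-homomorphisms
\[
 \Phi_n\colon E_n\to E_{n+1},\qquad \Phi_n(f)(x)\coloneqq\phi_{x/L_{n+1}}\big(f(x)\big),
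\]
and write $\Phi_{m,n}\colon E_n\to E_m$ for their composites.

Along with $L_n$ we choose a dense sequence $(f_{n,k})_k$ in $E_n$ and a compact $\sigma$-invariant set $\Omega_n\subseteq E_n$. Once $L_1,\dots,L_n$ are fixed, let $\Omega_n$ be the union of the $\sigma$-orbits of all elements of
\[
 \Phi_{n-1}(\Omega_{n-1})\cup\{\Phi_{n,m}(f_{m,k}): m,k\le n\},
\]
where the first set is omitted if $n=1$. It is compact because $\sigma$ is periodic on $E_n$. For $f\in E_n$ we have
\[
 \big(\sigma_t\Phi_n(f)-\Phi_n(\sigma_tf)\big)(x)
 =\big(\phi_{(x+t)/L_{n+1}}-\phi_{x/L_{n+1}}\big)\big(f(x+t)\big).
\]
The values of the functions in $\Omega_n$ form a compact subset of $R$, on which $y\mapsto\phi_y$ is uniformly continuous. So we can take $L_{n+1}\ge 2L_n$ to be a multiple of $L_n$ so large that
\begin{equation}\label{eq:approx}
 \|\sigma_t\Phi_n(f)-\Phi_n(\sigma_tf)\|\le2^{-n}\qquad(f\in\Omega_n,\ |t|\le L_n).
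\end{equation}

Let $E\coloneqq\varinjlim(E_n,\Phi_n)$, with canonical maps $\iota_n\colon E_n\to E$. The sets $\iota_n(\Omega_n)$ increase, and their union is dense. Since $\Phi_n(f)(0)=f(0)$, evaluation at $0$ defines a $^*$-homomorphism $\pi\colon E\to R$. The constant functions in $E_1$ provide a splitting.

\emph{Step 2: the flow.}
Fix $t\in\R$. For $f\in E_n$, put
\begin{equation}\label{eq:flow}
 \alpha_t(\iota_n(f))\coloneqq\lim_{m\to\infty}\iota_m\big(\sigma_t\Phi_{m,n}(f)\big).
\end{equation}
By \eqref{eq:approx}, the limit exists for $f=f_{n,k}$, and hence for all $f\in E_n$. This gives compatible $^*$-homomorphisms $E_n\to E$, so \eqref{eq:flow} defines an endomorphism $\alpha_t$ of $E$. Clearly $\alpha_0=\id_E$. Summing \eqref{eq:approx} gives
\begin{equation}\label{eq:close}
 \|\alpha_t(\iota_n(f))-\iota_n(\sigma_tf)\|\le2^{1-n}\qquad(f\in\Omega_n,\ |t|\le L_n).
\end{equation}
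As $\Omega_n$ is $\sigma$-invariant, three applications of \eqref{eq:close} show that
\[
 \|\alpha_s\alpha_t(a)-\alpha_{s+t}(a)\|\le3\cdot2^{1-n}\qquad(a\in\iota_n(\Omega_n),\ |s|+|t|\le L_n).
\]
Letting $n\to\infty$, we get $\alpha_s\alpha_t=\alpha_{s+t}$. Moreover, for $a\in\bigcup_n\iota_n(\Omega_n)$, \eqref{eq:close} exhibits $t\mapsto\alpha_t(a)$ as a locally uniform limit of continuous functions. Hence $\alpha$ is a flow.

\emph{Step 3: $E$ has no nontrivial $\alpha$-invariant ideals.}
Suppose that $J$ is such an ideal, and take $a\in J$ of norm one. Choose $n\ge2$ and $f\in\Omega_n$ with $\|\iota_n(f)-a\|<\frac14$, so that $\|f\|>\frac34$. Put $g\coloneqq\Phi_n(f)\in\Omega_{n+1}$. By \eqref{eq:close} and the invariance of $J$,
\begin{equation}\label{eq:dist}
 \mathrm{dist}\big(\iota_{n+1}(\sigma_tg),J\big)<\tfrac14+2^{-n}\le\tfrac12
\end{equation}
for $|t|\le L_{n+1}$. By periodicity this holds for all $t\in\R$.

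Since $1\notin J$, the image of $E_{n+1}$ in $E/J$ is nonzero, and so it has an irreducible representation. On $E_{n+1}$ this representation has the form $h\mapsto\rho(h(x))$, for some $x\in\R$ and some irreducible representation $\rho$ of $R$. Applying it to $\sigma_tg$, we see from \eqref{eq:dist} that
\[
 \|\rho(g(y))\|<\tfrac12\qquad\text{for all }y\in\R .
\]
The interval $[\frac14L_{n+1},\frac34L_{n+1}]$ has length at least $L_n$, so it contains a point $y$ with $\|f(y)\|=\|f\|$. At this point $g(y)=\psi(f(y))$. As $\psi$ is full, $\rho\circ\psi$ is injective and therefore isometric. Thus $\|\rho(g(y))\|=\|f\|>\frac34$, a contradiction.

\emph{Step 4: the crossed product is simple.}
Let $\Lambda\coloneqq\bigcup_nL_n^{-1}\Z$, a dense subgroup of $\R$. For $\lambda\in L_n^{-1}\Z$, the function $x\mapsto e^{2\pi i\lambda x}1_R$ is a central unitary in $E_m$ for all $m\ge n$, and the connecting maps preserve it. It therefore defines a central unitary $u_\lambda\in E$, and \eqref{eq:flow} gives $\alpha_t(u_\lambda)=e^{2\pi i\lambda t}u_\lambda$.

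If $v_t$ are the canonical unitary multipliers of $E\rtimes_\alpha\R$, this says that $u_\lambda^*v_tu_\lambda=e^{2\pi i\lambda t}v_t$. So the dual automorphism $\hat\alpha_\lambda$ is inner for $\lambda\in\Lambda$. By continuity, every ideal of $E\rtimes_\alpha\R$ is invariant under the whole dual flow. By Takai duality, the $\hat\alpha$-invariant ideals are exactly those of the form $J\rtimes_\alpha\R$ with $J$ an $\alpha$-invariant ideal of $E$ (see \cite{GL}). Step 3 completes the proof.
\end{proof}

The hypothesis of Theorem \ref{thm:resolution} is restrictive; for instance, it forces all nonzero projections in $R$ to be full. The next lemma provides enough examples.

\begin{lemma}\label{lem:homotopy}
Let $A$ be a separable nuclear \cstar-algebra and let $R\coloneqq\widetilde{SA}\otimes\Oinf$. Then $\id_R$ is homotopic to a full endomorphism.
\end{lemma}

\begin{proof}
We first check that the map $S\to S\otimes\Otwo$, $g\mapsto g\otimes1$, is null-homotopic. Identify $S$ with $C_0(\T\setminus\{1\})$. Then $^*$-homomorphisms $S\to S\otimes\Otwo$ correspond to loops based at $1$ in the unitary group $\mathcal U(\Otwo)$, and our map corresponds to $z\mapsto z1$. For a projection $p\in\Otwo$, let $\ell(p)\in\pi_1(\mathcal U(\Otwo))$ be the class of $z\mapsto zp+1-p$. Then $\ell$ is homotopy invariant and additive on orthogonal projections. By \cite{Cuntz}, all projections in $\Otwo$ other than $0$ and $1$ are homotopic, so $\ell$ has a constant value $\ell_0$ on them. Each nonzero projection is the sum of two nonzero orthogonal projections. Hence $\ell_0=2\ell_0$ and $\ell(1)=2\ell_0=0$, as required.

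Write $X\coloneqq\widetilde{SA}$, and let $\varepsilon\colon X\to\C$ be the canonical character. Tensoring the null-homotopy with $\id_A$ and unitizing, we obtain a homotopy of unital $^*$-homomorphisms
\[
 h_s\colon X\to X\otimes\Otwo,\qquad h_0(x)=x\otimes1,\quad h_1(x)=\varepsilon(x)1 .
\]
By Kirchberg's embedding theorem \cite{KP}, there is a unital embedding $\kappa\colon X\otimes\Otwo\to\Otwo$. Put $\theta\coloneqq\kappa\circ h_0$, which is injective. The maps $x\mapsto1\otimes\kappa(h_s(x))$ form a homotopy from $1\otimes\theta$ to $h_1$. Therefore $h_0$ is homotopic to $1\otimes\theta$.

Choose a nonzero projection $q\in\Oinf$ with trivial $K_0$-class, and regard $\Otwo$ as a unital subalgebra of $q\Oinf q$. By the previous paragraph, the maps $j,j'\colon X\to X\otimes\Oinf$ given by
\[
 j(x)\coloneqq x\otimes1,\qquad j'(x)\coloneqq x\otimes(1-q)+1\otimes\theta(x)
\]
are homotopic.

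Fix an isomorphism $\mu\colon\Oinf\otimes\Oinf\to\Oinf$. Every unital endomorphism of $\Oinf$ is asymptotically unitarily equivalent to the identity (see \cite{Phillips} or \cite[Theorem B]{Gabe}). It is then homotopic to the identity, as $\mathcal U(\Oinf)$ is connected. Applying this to $y\mapsto\mu(1\otimes y)$, we get homotopies
\[
 \id_R\simeq(\id_X\otimes\mu)\circ(j\otimes\id_{\Oinf})\simeq(\id_X\otimes\mu)\circ(j'\otimes\id_{\Oinf})\eqqcolon\psi .
\]
For nonzero $r\in R$, the element
\[
 \big(1\otimes\mu(q\otimes1)\big)\psi(r)=1\otimes\mu\big((\theta\otimes\id_{\Oinf})(r)\big)
\]
is nonzero and lies in the simple unital subalgebra $1\otimes\Oinf$. So the ideal generated by $\psi(r)$ contains $1$.
\end{proof}

\begin{cor}\label{cor:resolution}
Let $A$ be a separable nuclear \cstar-algebra and let $R\coloneqq\widetilde{SA}\otimes\Oinf$. There is a Kirchberg algebra $B\in\langle A\rangle$ with a flow such that $R\otimes\K$ is a retract of $B\rtimes\R$. In particular, $R\prec B$.
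\end{cor}

\begin{proof}
By Lemma \ref{lem:homotopy}, Theorem \ref{thm:resolution} applies to $R$. Set $B\coloneqq(E\rtimes_\alpha\R)\otimes\Oinf$. This is a Kirchberg algebra, and $R$, $C(\T,R)$, $E$ and $B$ all lie in $\langle A\rangle$. For the flow $\hat\alpha\otimes\id$ we have $B\rtimes\R\cong E\otimes\K\otimes\Oinf$. This algebra has $R\otimes\K\otimes\Oinf\cong R\otimes\K$ as a retract.
\end{proof}

\section{Removing the unit}\label{sec:unital}

To apply Corollary \ref{cor:resolution}, we need to recover an algebra from a unitization. Passing to an ideal is not among the steps in Definition \ref{def:prec}, so we proceed in two stages. First, a crossed product makes the primitive ideal space compact, which leads to a unital algebra $U$. Then an inductive limit recovers $U$ from $\widetilde{SU}$.

\begin{lemma}\label{lem:compact}
Let $A$ be a nonzero separable nuclear \cstar-algebra. There is a \cstar-algebra $F\in\langle A\rangle$ with a flow $\tau$ such that $A$ is a retract of $F$ and the primitive ideal space of $F\rtimes_{\tau_1}\Z$ is compact.
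\end{lemma}

\begin{proof}
Let $k\in A$ be a strictly positive contraction. For $r\in\R$, put $a_r\coloneqq g_r(k)$, where $g_r\in C_0(0,1]$ is given by
\[
 g_r(\lambda)\coloneqq\min\{1,\max\{0,r+\log\lambda\}\}.
\]
The $a_r$ are commuting positive contractions which increase with $r$ and form an approximate unit as $r\to\infty$. We have $\|a_r-a_{r'}\|\le|r-r'|$. Since $g_r=1$ wherever $g_{r-1}\ne0$, we also have
\begin{equation}\label{eq:dominate}
 a_{r-1}\le2\,(a_r-\tfrac12)_+ .
\end{equation}

We work inside $C_b(\R,A)$. Let $F_0\cong C(\T,A)$ consist of the functions which converge to a common limit at $+\infty$ and $-\infty$. For $s\in\R$, define
\[
 e_s(t)\coloneqq a_{|t+s|},
\]
and let $F_1$ be the \cstar-algebra generated by all $e_s$. It is commutative, and it is separable because $s\mapsto e_s$ is norm continuous. If $f\in F_0$, then $e_s(t)f(t)\to f(\infty)$ as $|t|\to\infty$, so $e_sf\in F_0$. Hence
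\[
 F\coloneqq F_0+F_1
\]
is a separable \cstar-algebra containing $F_0$ as an ideal with commutative quotient. Thus $F$ is nuclear and lies in $\langle A\rangle$. Translation, $(\tau_sf)(t)=f(t+s)$, preserves $F_0$ and sends $e_{s'}$ to $e_{s+s'}$. It is continuous on $F_0$ and on $F_1$, so it defines a flow on $F$. The constant functions and evaluation at $0$ make $A$ a retract of $F$.

Let $J$ be the ideal of $F$ generated by the elements $(e_m-\frac12)_+$, $m\in\Z$. We claim that $J=F$. For $m\ge1$, put
\[
 c_m\coloneqq(e_m-\tfrac12)_++(e_{-m}-\tfrac12)_+\in J .
\]
One of the two numbers $|t\pm m|$ equals $|t|+m$, so \eqref{eq:dominate} gives $a_{|t|+m-1}\le2c_m(t)$ for all $t$. Consequently $e_s\le2c_m$ whenever $m\ge|s|+1$, and so $F_1\subseteq J$. The constant function $a_{m-1}$ is also dominated by $2c_m$. These constant functions form an approximate unit for $F_0$, so $F_0\subseteq J$. This proves the claim.

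In $F\rtimes_{\tau_1}\Z$, the elements $(e_m-\frac12)_+$ are all unitarily conjugate. By the claim, $(e_0-\frac12)_+$ therefore generates the crossed product as an ideal. So the image of $e_0$ in each primitive quotient has norm at least $\frac12$. The set of primitive ideals defined by such an inequality is always compact \cite[3.3.7]{Dixmier}.
\end{proof}

\begin{prop}\label{prop:unital}
Let $A$ be a nonzero separable nuclear \cstar-algebra. There is a nonzero unital \cstar-algebra $U\in\langle A\rangle$ with $U\cong U\otimes\Oinf$ and $A\prec U$.
\end{prop}

\begin{proof}
Put $A_1\coloneqq A\otimes D\in\langle A\rangle$. Then $A\prec A_1$ by Lemma \ref{lem:basic}(4), and $A_1\cong A_1\otimes\Oinf$. Let $(F,\tau)$ be given by Lemma \ref{lem:compact} for $A_1$.

Equip $F\otimes C(\R/\Z)$ with the tensor product of $\tau$ and the rotation flow. By Green's imprimitivity theorem \cite[Chapter 4]{Williams}, its crossed product by $\R$ is stably isomorphic to $F\rtimes_{\tau_1}\Z$. Since $A_1$ is a retract of $F\otimes C(\R/\Z)$, Lemma \ref{lem:basic} gives
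\[
 A_1\prec F\otimes C(\R/\Z)\prec F\rtimes_{\tau_1}\Z .
\]
Tensoring with $\Oinf$, we obtain $A_1\prec Q$, where $Q\coloneqq(F\rtimes_{\tau_1}\Z)\otimes\Oinf\in\langle A\rangle$.

The algebra $Q$ is separable and purely infinite, and its primitive ideal space is compact. By a result of Pasnicu and R\o rdam \cite[Proposition 2.7]{PR}, any such algebra contains a full projection $p$. The corner $U\coloneqq pQp$ is stably isomorphic to $Q$. It absorbs $\Oinf$, since this property passes to hereditary subalgebras \cite[Section 3]{TW}.
\end{proof}

\begin{lemma}\label{lem:suspension}
If $U$ is a nonzero unital separable nuclear \cstar-algebra, then $U\prec\widetilde{SU}$.
\end{lemma}

\begin{proof}
Identify $S$ with $C_0(\T\setminus\{1\})$ and put $\check g(z)\coloneqq g(\bar z)$. The loop $z\mapsto\diag(z,\bar z)$ is null-homotopic in the unitary group of $M_2$. So there is a homotopy of $^*$-homomorphisms $\eta_s\colon S\to M_2(S)$ with $\eta_0=0$ and $\eta_1(g)=\diag(g,\check g)$.

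Let $H_n\coloneqq C_0((-n,n),U)$. These algebras are isomorphic to $SU$, and their union is dense in $C_0(\R,U)$. As $U$ is unital, we can identify
\[
 S\tilde H_n=\{f\in C([-n,n],S\otimes U): f(-n)=f(n)=g\otimes1\text{ for some }g\in S\}.
\]
For such $f$ and $g$, define
\[
 \lambda_n(f)(x)\coloneqq
 \begin{cases}
 \diag\big(f(x),\,\check g\otimes1\big),&|x|\le n,\\
 \eta_{n+1-|x|}(g)\otimes1,&n\le|x|\le n+1 .
 \end{cases}
\]
The two formulas agree for $|x|=n$, and the second vanishes for $|x|=n+1$. We thus obtain a $^*$-homomorphism $\lambda_n\colon S\tilde H_n\to M_2(SH_{n+1})$. On the ideal $SH_n$, where $g=0$, it is the inclusion into the upper left corner.

Now consider the sequence
\[
 SH_1\subseteq S\tilde H_1\xrightarrow{\lambda_1}M_2(SH_2)\subseteq M_2(S\tilde H_2)\xrightarrow{\id\otimes\lambda_2}M_4(SH_3)\subseteq\cdots .
\]
The odd terms show that its limit is $S(SU)\otimes\K$. After tensoring with $\K$, the even terms are all isomorphic to $S\widetilde{SU}\otimes\K$. Together with Lemma \ref{lem:basic}(2), this gives
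\[
 U\prec S(SU)\prec S\widetilde{SU}\prec\widetilde{SU}.\qedhere
\]
\end{proof}

Kirchberg showed that each separable nuclear \cstar-algebra is KK-equivalent to a Kirchberg algebra (see \cite[Section 8.4]{Rordam}). We have arrived at a counterpart of this reduction, in which the given algebra is recovered up to isomorphism.

\begin{thm}\label{thm:reduction}
For every separable nuclear \cstar-algebra $A$, there is a Kirchberg algebra $B\in\langle A\rangle$ with $A\prec B$.
\end{thm}

\begin{proof}
The zero algebra is a retract of $\Oinf$, so assume that $A\neq0$. Take $U$ from Proposition \ref{prop:unital}. By Lemmas \ref{lem:suspension} and \ref{lem:basic}(3), and by Corollary \ref{cor:resolution} applied to $U$, we have
\[
 A\prec U\cong U\otimes\Oinf\prec\widetilde{SU}\otimes\Oinf\prec B
\]
for some Kirchberg algebra $B\in\langle U\rangle\subseteq\langle A\rangle$.
\end{proof}

\section{Kirchberg algebras as inductive limits}\label{sec:Kirchberg}

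As in \cite{EST}, we need to realize KK-elements by $^*$-homomorphisms. We use Kirchberg's existence theorem in the following form, taken from \cite[Theorem A]{Gabe}:

\medskip
\noindent\emph{Let $V$ and $W$ be separable nuclear \cstar-algebras, and suppose that $W$ contains a full, properly infinite projection. Then every element of $KK(V,W)$ is the class of a full $^*$-homomorphism $V\to W$.}
\medskip

\begin{lemma}\label{lem:limit}
Let $V$ be a nonzero unital separable nuclear \cstar-algebra with $V\cong V\otimes\Oinf$. If a Kirchberg algebra $B$ is a KK-retract of $V$, then $B\prec V$.
\end{lemma}

\begin{proof}
Both $B$ and $V$ contain full, properly infinite projections. So there are full $^*$-homomorphisms $\varphi\colon B\to V$ and $\chi\colon V\to B$ such that $\chi\circ\varphi$ has the KK-class of $\id_B$. Let $B_\infty$ be the limit of
\[
 B\xrightarrow{\ \varphi\ }V\xrightarrow{\ \chi\ }B\xrightarrow{\ \varphi\ }V\xrightarrow{\ \chi\ }\cdots .
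\]
It is a limit of copies of $V$, so $B_\infty\prec V$. It is also a limit of copies of $B$ along the injective map $\chi\circ\varphi$, so it is a Kirchberg algebra.

For every separable $W$, the map $\chi\circ\varphi$ induces the identity on $KK^*(B,W)$. By the Milnor $\varprojlim^1$-sequence for nuclear inductive systems \cite[21.5.2]{BlK}, the canonical map $B\to B_\infty$ induces an isomorphism $KK(B_\infty,W)\to KK(B,W)$. Hence it is a KK-equivalence, and $B$ is stably isomorphic to $B_\infty$.
\end{proof}

\begin{cor}\label{cor:limit}
If a Kirchberg algebra $B$ is KK-equivalent to a separable nuclear \cstar-algebra $Y$, then $B\prec\tilde Y\otimes C(M)$.
\end{cor}

\begin{proof}
By split exactness, $Y$ is a KK-retract of $\tilde Y$. In turn, $\tilde Y$ is a retract of $\tilde Y\otimes C(M)$, which is KK-equivalent to $\tilde Y\otimes D$. Lemmas \ref{lem:limit} and \ref{lem:basic}(4) now give $B\prec\tilde Y\otimes D\prec\tilde Y\otimes C(M)$.
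\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1)$\Rightarrow$(2). Let $A\in\cN$, so that $\langle A\rangle=\cN$. By Theorem \ref{thm:reduction}, we have $A\prec B$ for a Kirchberg algebra $B\in\cN$. This algebra is KK-equivalent to a separable commutative \cstar-algebra $Y$. By Corollary \ref{cor:limit},
\[
 A\prec B\prec\tilde Y\otimes C(M),
\]
and the last algebra is separable, unital and commutative.

The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) follow from the definitions, and (4)$\Rightarrow$(1) is the theorem of Rosenberg and Schochet \cite{RS}.

It remains to count the steps. Proposition \ref{prop:unital} uses two inductive limits and three crossed products. Lemma \ref{lem:suspension} uses one and three, Corollary \ref{cor:resolution} one and one, and Corollary \ref{cor:limit} one and two.
\end{proof}

\section{Proof of Theorem \ref{thm:KK} and of the corollaries}

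\begin{proof}[Proof of Theorem \ref{thm:KK}]
If $A\prec Y$ and $Y\in\cC$, then $A\in\cC$. The class $\cC$ is closed under suspension, unitization and countable direct sums. It is also closed under tensoring with $C(M)$: a triangulation of $M$ gives a finite composition series of $Y\otimes C(M)$ with subquotients of the form $Y\otimes C_0(\R^k)$.

Let $\cL$ consist of the separable nuclear \cstar-algebras which are KK-equivalent to a member of $\cC$. We claim that $\cL$ is saturated. To see this, we use the triangulated structure of KK \cite[Section 2]{MN}. Clearly $\cL$ is closed under suspension and countable direct sums. By Bott periodicity, every KK-morphism between members of $\cL$ is isomorphic to an element $x\in KK(SQ,I)\cong KK^1(Q,I)$ with $I,Q\in\cC$. Such an element is represented by a semisplit extension
\[
 0\to I\otimes\K\to X\to Q\to0 .
\]
Then $X\in\cC$, and $X$ is a cone of $x$. Thus $\cL$ is closed under cones. Extensions of separable nuclear algebras are semisplit and so give exact triangles. Inductive limits of such algebras are KK-equivalent to homotopy colimits \cite[Section 2]{MN}, which are cones of morphisms between countable direct sums. The claim follows.

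Now let $A\in\cL$. Theorem \ref{thm:reduction} provides a Kirchberg algebra $B\in\langle A\rangle\subseteq\cL$ with $A\prec B$. By the definition of $\cL$, the algebra $B$ is KK-equivalent to some $Y\in\cC$. Corollary \ref{cor:limit} gives
\[
 A\prec B\prec\tilde Y\otimes C(M)\in\cC .
\]
Hence $\cC=\cL$, and so $\cC$ is saturated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:injective}]
The class $\cN$ has the stated properties. Let $\cC$ be any class which has them. By Theorem \ref{thm:KK}, it suffices to show that $\cC$ is closed under all inductive limits, for then it is saturated and contains $\cN$. This is the usual telescope argument.

Let $A=\varinjlim(A_n,\varphi_n)$ with $A_n\in\cC$. Starting from $T_1\coloneqq A_1$ and $\varepsilon_1\coloneqq\id$, define algebras $T_n$ and surjections $\varepsilon_n\colon T_n\to A_n$ by
\[
 T_{n+1}\coloneqq\{(x,f)\in T_n\oplus C([0,1],A_{n+1}): f(0)=\varphi_n(\varepsilon_n(x))\},\qquad
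 \varepsilon_{n+1}(x,f)\coloneqq f(1).
\]
Then $T_{n+1}$ is an extension of $T_n$ by $CA_{n+1}$, and $CA_{n+1}$ is an extension of $A_{n+1}$ by $SA_{n+1}$. So all $T_n$ lie in $\cC$, and by the two-out-of-three property so do all $\ker\varepsilon_n$.

Pairing $x$ with the constant function $\varphi_n(\varepsilon_n(x))$ gives an injective map $T_n\to T_{n+1}$ which covers $\varphi_n$. In the limit we get an extension
\[
 0\to\varinjlim\ker\varepsilon_n\to\varinjlim T_n\to A\to0 .
\]
Its first two terms are limits with injective connecting maps. Hence $A\in\cC$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
By Theorem \ref{thm:main}, $\cC$ contains $\cN$. Let $A$ be separable and nuclear, so that $CA\in\cC$. In case (1), $A$ is a quotient of $CA$. In case (2), $SA$ is an ideal of $CA$, and $A\prec SA$.

For case (3), use Theorem \ref{thm:reduction} to find a Kirchberg algebra $B$ with $A\prec B$. Passing to a corner, we may assume that $B$ is unital. Let $Y$ be the unital Kirchberg algebra in $\cN$ with $K_0(Y)=\Z^2$, $[1_Y]=0$ and $K_1(Y)=0$. By the Kirchberg--Phillips theorem, it has an automorphism $\beta$ with
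\[
 K_0(\beta)=\begin{pmatrix}2&1\\1&1\end{pmatrix}.
\]
Since $1-K_0(\beta)$ is invertible, the Pimsner--Voiculescu sequence shows that $K_*(Y\rtimes_\beta\Z)=0$. By the UCT, $Y\rtimes_\beta\Z$ is KK-equivalent to $0$.

Put $V\coloneqq B\otimes Y$. Then $V\rtimes_{\id\otimes\beta}\Z=B\otimes(Y\rtimes_\beta\Z)$ is nuclear and KK-equivalent to $0$, so it lies in $\cN\subseteq\cC$. Its crossed product by the dual action of $\T$ is $V\otimes\K$, and hence $V\in\cC$. Finally, $Y$ is KK-equivalent to $\C^2$, so $B$ is a KK-retract of $V$. Lemma \ref{lem:limit} gives $A\prec B\prec V$, and therefore $A\in\cC$.
\end{proof}

\begin{remark}
Some authors leave crossed products by $\R$ out of the definition of the bootstrap class (see for instance \cite{GIK}). Our arguments depend on flows, and we make no claim about that variant. We also do not know whether Theorem \ref{thm:main} remains true if only injective connecting maps are allowed and, at the same time, the two-out-of-three property is omitted.
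\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Purely infinite $C^*$-algebras arising from dynamical systems}, Bull. Soc. Math. France \textbf{125} (1997), 199--225.

\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{BlK} B.~Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., MSRI Publications 5, Cambridge University Press, 1998.

\bibitem{BlOA} B.~Blackadar, \emph{Operator algebras}, Encyclopaedia of Mathematical Sciences 122, Springer, 2006.

\bibitem{CETWW} J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White and W.~Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. \textbf{224} (2021), 245--290.

\bibitem{Cuntz} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. (2) \textbf{113} (1981), 181--197.

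\bibitem{Dixmier} J.~Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem{EST} D.~Enders, A.~Schemaitat and A.~Tikuisis, \emph{Corrigendum to ``K-theoretic characterization of $C^*$-algebras with approximately inner flip''}, arXiv:2303.11106.

\bibitem{FS} T.~Fack and G.~Skandalis, \emph{Connes' analogue of the Thom isomorphism for the Kasparov groups}, Invent. Math. \textbf{64} (1981), 7--14.

\bibitem{Floyd} E.~E. Floyd, \emph{A nonhomogeneous minimal set}, Bull. Amer. Math. Soc. \textbf{55} (1949), 957--960.

\bibitem{Gabe} J.~Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024), no.~1461; arXiv:1910.06504.

\bibitem{GIK} E.~Ghamari, C.~Ingalls and D.~Kucerovsky, \emph{Remarks on computing the Grothendieck rings of $C^*$-algebras}, arXiv:2307.15639.

\bibitem{Goodearl} K.~R. Goodearl, \emph{Notes on a class of simple $C^*$-algebras with real rank zero}, Publ. Mat. \textbf{36} (1992), 637--654.

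\bibitem{GL} E.~C. Gootman and A.~J. Lazar, \emph{Applications of non-commutative duality to crossed product $C^*$-algebras determined by an action or coaction}, Proc. London Math. Soc. (3) \textbf{59} (1989), 593--624.

\bibitem{KP} E.~Kirchberg and N.~C. Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem{KR} E.~Kirchberg and M.~R\o rdam, \emph{Purely infinite $C^*$-algebras: ideal-preserving zero homotopies}, Geom. Funct. Anal. \textbf{15} (2005), 377--415.

\bibitem{LS} M.~Laca and J.~Spielberg, \emph{Purely infinite $C^*$-algebras from boundary actions of discrete groups}, J. Reine Angew. Math. \textbf{480} (1996), 125--139.

\bibitem{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem{PR} C.~Pasnicu and M.~R\o rdam, \emph{Purely infinite $C^*$-algebras of real rank zero}, J. Reine Angew. Math. \textbf{613} (2007), 51--73.

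\bibitem{Phillips} N.~C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. \textbf{5} (2000), 49--114.

\bibitem{Rordam} M.~R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, in: Encyclopaedia of Mathematical Sciences 126, Springer, 2002, 1--145.

\bibitem{RS} J.~Rosenberg and C.~Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. \textbf{55} (1987), 431--474.

\bibitem{TWW} A.~Tikuisis, S.~White and W.~Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. (2) \textbf{185} (2017), 229--284.

\bibitem{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Williams} D.~P. Williams, \emph{Crossed products of $C^*$-algebras}, Mathematical Surveys and Monographs 134, American Mathematical Society, 2007.

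\end{thebibliography}

\end{document}
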